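\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\vphi}{\varphi}
\newcommand{\nn}{\mathbf n}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Gradient stability: optimal dependence on $n$ and $p$]{Gradient stability for the Sobolev inequality:\\ optimal dependence on $n$ and $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

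\begin{abstract}
We determine, up to an absolute factor, the best constant in the sharp bound for $\|\na u-\na v\|_{L^p}$ in terms of the Sobolev deficit of $u$, simultaneously for all $1<p<n$. The proof passes through a quantitative isoperimetric inequality with optimal dependence on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $1<p<n$, and write $p^*=np/(n-p)$ and $p'=p/(p-1)$. Denote by $S=S_{p,n}$ the best constant in the Sobolev inequality
\[
\|\na u\|_{L^p}\ge S\|u\|_{L^{p^*}},\qquad u\in\dot W^{1,p}(\R^n).
\]
By \cite{Au,Ta,CNV}, the set $\M$ of extremals consists of the real multiples of the \emph{bubbles}
\[
v(z)=r^{-n/p^*}v_1\big((z-y)/r\big),\qquad v_1(z)^{p^*}=c_0(1+|z|^{p'})^{-n},
\]
where $r>0$, $y\in\R^n$, and $c_0$ is fixed by $\|v_1\|_{L^{p^*}}=1$. The \emph{deficit} of $u$ is
\[
\delta(u):=\|\na u\|_{L^p}^p-S^p\|u\|_{L^{p^*}}^p .
\]

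Brezis and Lieb \cite{BL} asked whether $\delta(u)$ bounds the distance from $u$ to $\M$. Bianchi and Egnell \cite{BE} settled the case $p=2$, and Cianchi, Fusco, Maggi, and Pratelli \cite{CFMP} bounded the $L^{p^*}$ distance for all $p$. For the distance between gradients one looks for an estimate
\begin{equation}\label{stab}
\frac{\delta(u)}{\|\na u\|_{L^p}^p}\ge c_{n,p}\inf_{v\in\M}\Big(\frac{\|\na u-\na v\|_{L^p}}{\|\na u\|_{L^p}}\Big)^{\zeta}.
\end{equation}
Figalli and Neumayer \cite{FN} proved \eqref{stab} for $p\ge2$ with a large exponent $\zeta$, and Neumayer \cite{Ne} extended it to $1<p<n$. Figalli and Zhang \cite{FZ} obtained the optimal exponent
\[
\zeta=\max\{2,p\},
\]
which we use from now on; see \cite[Appendix]{FP} for a refinement. These proofs rely on compactness and give no information on the best constant $c_{n,p}$. Dolbeault, Esteban, Figalli, Frank, and Loss \cite{DEFFL} showed that $c_{n,2}$ is of order $1/n$. Recently Zhou and Zou \cite{ZZ} proved that $c_p/n\le c_{n,p}\le C_p/n$ for each fixed $p>1$. Their theorem does not determine how the constant depends on $p$.

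Our main result gives the dependence on both parameters in the whole range. Set
\[
K=K_{n,p}:=\frac{(n+p')^2}{n}.
\]

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $n\ge2$, all $1<p<n$, and all nonzero $u\in\dot W^{1,p}$,
\begin{equation}\label{mainineq}
\inf_{v\in\M}\frac{\|\na u-\na v\|_{L^p}}{\|\na u\|_{L^p}}\le C\Big(K_{n,p}\,\frac{\delta(u)}{\|\na u\|_{L^p}^p}\Big)^{1/\max\{2,p\}}.
\end{equation}
There is also an absolute constant $c>0$ such that, for every pair $(n,p)$, \eqref{mainineq} is false with $c$ in place of $C$.
\end{theorem}

\begin{corollary}\label{cor}
For an absolute constant $C$, the best constant in \eqref{stab} satisfies
\begin{align*}
C^{-1}\min\{n^{-1},n(p-1)^2\}&\le c_{n,p}\le C\min\{n^{-1},n(p-1)^2\}&&\text{if }p\le2,\\
C^{-p}n^{-1}&\le c_{n,p}\le 2p\,n^{-1}&&\text{if }p\ge2.
\end{align*}
\end{corollary}

Thus the law $1/n$ holds uniformly for $1+1/n\le p\le 2$, a different law takes over for $p<1+1/n$, and in a fixed dimension nothing degenerates as $p\to n$.

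The proof requires a result at the endpoint $p=1$. Let $B$ be the unit ball. For a set $E$ of finite perimeter with $|E|=|B|$, let $D(E):=P(E)/P(B)-1$.

\begin{theorem}\label{iso}
There is an absolute constant $C$ such that, for all $n\ge2$ and all such $E$,
\begin{equation}\label{isoineq}
\inf_{y\in\R^n}\frac1{|B|}\int_{(E-y)\Delta B}\min\big\{1,n\big|\log|z|\big|\big\}\,dz\le Cn\,D(E).
\end{equation}
In particular, $\inf_y\big(|(E-y)\Delta B|/|B|\big)^2\le Cn\,D(E)$.
\end{theorem}

Two distant equal balls have $D(E)=2^{1/n}-1$, so the factor $n$ is optimal. The quadratic bound for the asymmetry is due to Fusco, Maggi, and Pratelli \cite{FuMP}. Other proofs and stronger forms appear in \cite{FiMP,CL,FJ,HL}, and \cite{FiMP} gives a constant polynomial in $n$. A dimension-free estimate in Gauss space is proved in \cite{BBJ}. To our knowledge, the linear dependence in Theorem~\ref{iso} is new.

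The constants $C$ in both theorems can be traced through the proofs, although we have not computed them.

\section{Theorem \ref{main}: idea of the proof}

Throughout, $C$ and $c$ are positive absolute constants that may change from line to line, and
\[
A\lesssim A'\quad\text{means}\quad A\le C^pA'.
\]
Such factors are harmless, since we take a $\zeta$-th root at the end.

\subsection{The level set approach}
The deficit splits into a radial part, the isoperimetric deficits of the level sets of $u$, and the oscillation of $|\na u|$ along those level sets. We treat the radial part with the transport argument of \cite{CNV}, which \cite{CFMP} also used for radial stability. Theorem~\ref{iso} shows that most level sets are close to balls.

\subsection{Where this approach falls short}
These balls need not be concentric. In high dimension the nesting of the level sets is of little help, since the relevant level sets have very different volumes. The alternative is to linearize around a bubble, as in \cite{FN,FZ,ZZ}, but this gives estimates that degenerate at both ends of the range of $p$.

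\subsection{The solution}
We apply Theorem~\ref{iso} to a single level set and keep its center. A differential inequality carries the estimate to all other levels. Its source term is the local deficit, and its remaining terms are absorbed by a Hardy inequality.

Call $u$ \emph{admissible} if it is the convolution of a nonnegative function in $C_c(\R^n)$ with a Gaussian and $\|u\|_{L^{p^*}}=1$. For such $u$ write $\delta:=S^{-p}\delta(u)>0$, and let
\[
H(u,v):=\|u^{p^*/2}-v^{p^*/2}\|_{L^2}.
\]

\begin{proposition}\label{hell}
For every admissible $u$ there is a bubble $v$ with $H(u,v)^2\lesssim(n+p')\,p^*\delta$.
\end{proposition}

We pass from $H$ to gradients by convexity, in the spirit of \cite{Ne}. A truncation is needed for $p$ near $1$, and a Poincar\'e inequality for $p$ near $n$.

Related level set arguments for other inequalities appear in \cite{GMR,WL}; the latter also propagates asymmetry by a one-sided estimate. In the proof of Theorem~\ref{iso}, the spectral gap is that of Fuglede \cite{Fu}, and the excess is that of \cite{FJ}, studied by calibrations in \cite{HL}. The separation of small and large perturbations and the continuity argument follow \cite{DEFFL}. Polarization paths and dual test fields are also used in \cite{ZZ}.

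\subsection{Outline of the paper}
Section~\ref{prelim} fixes notation and collects elementary estimates. Section~\ref{sechell} proves Proposition~\ref{hell}, assuming Theorem~\ref{iso}. Section~\ref{secmain} proves Theorem~\ref{main} and Corollary~\ref{cor}. Section~\ref{seciso} proves Theorem~\ref{iso}, independently of Sections~\ref{sechell} and~\ref{secmain}. The appendix contains the proof of Lemma~\ref{tails}.

\section{Preliminaries}\label{prelim}

\subsection{The bubble in logarithmic coordinates}
Set
\[
a=n/p',\qquad \beta=n/p,\qquad k=a+1,\qquad x=p'\log|z|,\qquad s=\frac{e^x}{1+e^x}.
\]
Then $a+\beta=n$, $p^*=n/(\beta-1)$, and $kp'=n+p'\ge4$. We use four probability densities on $\R$, normalized by Beta integrals:
\begin{equation}\label{dens}
g=\text{const}\cdot s^a(1-s)^\beta,\quad M=p's\,g,\quad \mu=\frac{M}{p^*(1-s)},\quad \pi=\frac{(\beta-1)\,g}{(n-1)(1-s)}.
\end{equation}
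Here $g$ and $\mu$ are the laws of $x$ under $v_1^{p^*}dz$ and $S^{-p}|\na v_1|^pdz$. Note that
\[
g'/g=a-ns,\quad \pi'/\pi=a-(n-1)s,\quad nsg=aM,\quad a\mu=(n-1)s\pi .
\]

Write $M=e^{-V}$, so that $V'=(n+1)s-k$. Let $x_0$ be the point where $s=s_0:=k/(n+1)$, and set
\[
\omega=\frac{k\beta}{n+1},\qquad \lambda=\sqrt\omega+|V'|,\qquad T=\frac M\lambda,\qquad W=\max\Big\{1,\frac s{s_0}\Big\}.
\]
We have $\frac12\le\omega\le\min\{k,\beta\}$, $k\le2p\omega$, and $1-s_0\ge1/(2p)$. The function $T$ decreases to $0$ as $x$ moves away from $x_0$.

For $x\ge x_0$ let $L_x=(x,\infty)$ and $\vartheta=3/4$. For $x\le x_0$ let $L_x=(-\infty,x)$ and $\vartheta=\min\{3,3k/4\}$; at $x_0$ both choices are allowed. Finally, let $I_0=[x_0-1/(6\lambda(x_0)),x_0]$.

\begin{lemma}\label{tails}
\begin{enumerate}
\item[(a)] The functions $\lambda,M,s,W$ vary by at most an absolute factor on $\{x':|x'-x|\le1/(6\lambda(x))\}$. Also $ns\le kW\lesssim\lambda^2$ and $ns\lesssim\sqrt k\,\lambda$.
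\item[(b)] We have $c\le T(x_0)\le C$ and, for $j=0,1$,
\[
\int_{L_x}e^{\vartheta|x'-x|}\,W(x')^jM(x')\,dx'\le C\,W(x)^j\,T(x).
\]
For $x\in I_0$ this also holds with the half-line $(x,\infty)$ and $\vartheta=3/4$.
\item[(c)] $\big|\int_{x_0}^xT^{-1/2}\big|\le C\,T(x)^{-1/2}/\lambda(x)$.
\end{enumerate}
\end{lemma}

In particular $\int_{I_0}M\ge c$.

\subsection{Truncation of sets by balls}\label{sets}
In this subsection and in Section~\ref{seciso}, volumes are divided by $|B|$ and areas by $P(B)$. The isoperimetric inequality then reads $P(F)\ge|F|^\ka$, where $\ka:=1-1/n$.

Write $z=e^{h/n}\theta$, and let $\sigma$ be the uniform probability measure on the unit sphere. The volume element is $e^h\,dh\,d\sigma$. The ball $B^h$ of radius $e^{h/n}$ has volume $e^h$ and perimeter $e^{\ka h}$. The region \emph{beyond} $h$ is the exterior of $B^h$ if $h>0$, and $B^h$ itself if $h<0$.

Let $E$ be bounded with piecewise smooth boundary, $|E|=1$, and $D=D(E)$. Define
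\begin{itemize}
\item $\alpha(h)=\sigma\{\theta:e^{h/n}\theta\in E\Delta B\}$;
\item $m(h)\in[0,1]$, the volume of $E\Delta B$ beyond $h$;
\item $P_h$, the perimeter of $E$ beyond $h$, and $\Gamma(h)=P_h-\alpha(h)e^{\ka h}$.
\end{itemize}
For $0<\g\le1$ put
\[
N_\g(E)=\int_{E\Delta B}\min\{|h|,\g\}=\int_{-\g}^{\g}m(h)\,dh .
\]
The left side of \eqref{isoineq} is $\inf_yN_1(E-y)$.

Suppose that $\partial E\cap\partial B^h$ has zero area, and put $\tilde m=\sgn(h)\,m(h)$. One of the sets $E\cup B^h$, $E\cap B^h$ has volume $e^h+\tilde m$ and perimeter $e^{\ka h}+\Gamma(h)$. The other has volume $1-\tilde m$ and perimeter $1+D-\Gamma(h)$. Hence
\begin{equation}\label{trunc}
(e^h+\tilde m)^\ka-e^{\ka h}\le\Gamma(h)\le D+1-(1-\tilde m)^\ka .
\end{equation}

\subsection{Some useful inequalities}
Let $\Psi(t)=\min\{|t-1|,(t-1)^2\}$. For any measure and any bounded $\chi\ge0$,
\begin{equation}\label{CS}
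\int|F-1|\chi\le\Big(\int\Psi(F)\Big)^{1/2}\Big(\int\chi^2\Big)^{1/2}+\sup\chi\int\Psi(F).
\end{equation}
For $t>0$ let
\[
b(t)=t^p-1-p(t-1),\qquad \Theta(t)=\frac tn+\Big(1-\frac1n\Big)t^{-1/(n-1)}-1 .
\]
Both functions are convex and vanish to second order at $1$. Bounding their second derivatives on $(0,2]$, and using $b(t)\ge(t-1)^2$ when $p\ge2$, we get
\begin{equation}\label{bT}
p'\,b\ge c\Psi,\qquad n\,\Theta\ge c\Psi .
\end{equation}
We also use the following standard consequence of Taylor's formula (see \cite[Section 2.2]{ZZ} for the constants). For $A,A'\in\R^n$,
\begin{equation}\label{vec}
|A+A'|^p-|A|^p-p|A|^{p-2}A\cdot A'\gtrsim\frac1{p'}(|A|+|A'|)^{p-2}|A'|^2 .
\end{equation}

\section{Proof of Proposition \ref{hell}}\label{sechell}

Let $u$ be admissible and set $\e:=(n+p')p^*\delta$.

\subsection{Splitting the deficit}
Let $U=U(\rho)$ be the symmetric decreasing rearrangement of $u$, and let $E_\rho=\{u>U(\rho)\}$, so that $|E_\rho|=|B_\rho|$. Since $u$ is positive, real analytic and nonconstant, $\{\na u=0\}$ is a null set. Thus $U$ is strictly decreasing and locally absolutely continuous, $U'\ne0$ a.e., and a.e.\ level is regular.

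On a regular level, let $\av\cdot$ be the average for the probability measure proportional to $|\na u|^{-1}\mathcal H^{n-1}$ on $\partial E_\rho$. Put $X=|\na u|/|U'(\rho)|$ and $D=D(E_\rho/\rho)$. By the coarea formula,
\begin{equation}\label{coarea}
\av{X1_A}=\frac{\mathcal H^{n-1}(\partial E_\rho\cap A)}{\mathcal H^{n-1}(\partial B_\rho)},\qquad \av X=1+D,\qquad \int|\na u|^p=\int|U'|^p\av{X^p}\,d|B_\rho| .
\end{equation}

The law of $\xi=p'\log\rho$ under $U^{p^*}dz$ has density $f=aU^{p^*}|B_\rho|$. Let $\Phi$ be the increasing bijection of $\R$ with $f(\Phi)\Phi'=g$. After dilating $u$, we may assume $\Phi(x_0)=x_0$. We label levels by $x$, through $\xi=\Phi(x)$, and set
\[
J=\Phi',\qquad Z=J^{1/n-1},\qquad Y=Z\,\frac{ns+a(J-1)+J'/J}{ns}.
\]
The measure $|U'|^pd|B_\rho|$ equals $f^{1-p/n}(a-f'/f)^pd\xi$, up to a factor depending only on $n$ and $p$. At $\xi=\Phi(x)$ we have
\[
0\le a-f'/f=\big(ns+a(J-1)+J'/J\big)/J .
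\]
Comparing with the case $U=v_1$, we find that $Y\ge0$ and $S^{-p}|U'|^pd|B_\rho|=Y^p\mu\,dx$. From $a\mu=(n-1)s\pi$ and the formula for $\pi'/\pi$ we obtain
\begin{equation}\label{ode}
(Y-1)\mu=\Theta(Z)\pi-\frac1a\big((Z-1)\pi\big)'.
\end{equation}

We claim that $\liminf Z\pi=0$ at $\pm\infty$. Otherwise $J=Z^{-n/(n-1)}$ would be integrable at that end, and $\Phi$ would not be onto. Since $Y\mu$ is integrable and $\Theta\ge0$, integrating \eqref{ode} gives $\int(Y-1)\mu=\int\Theta(Z)\pi$, and then $Z\pi\to0$ at $\pm\infty$. Together with \eqref{coarea}, this yields
\[
\delta=\int\frac{\mathsf e}{p'}\,\mu+p\int\Theta(Z)\pi,\qquad
\frac{\mathsf e}{p'}:=Y^p\av{X^p}-1-p(Y-1)=\av{b(XY)}+pYD .
\]
As $\av{X^p}\ge1$, we also have $\mathsf e\ge p'b(Y)$. By \eqref{bT}, therefore,
\begin{equation}\label{elow}
\Psi(Y)+\av{\Psi(XY)}+p'YD\le C\mathsf e .
\end{equation}
Since $\mu\ge M/p^*$ and $\pi\ge g/p^*$,
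\begin{equation}\label{budget}
\int\mathsf e\,M\le\frac\e k,\qquad \int\Theta(Z)\,g\le p^*\delta\le\frac\e k,\qquad \int\Psi(Z)\,g\le C\,\frac{a\e}k .
\end{equation}
No smallness has been used so far. Since $H^2\le2$, for the rest of this section we may assume $\e\le C^{-p}$ with $C$ as large as we need.

\subsection{The radial profile}
Multiplying \eqref{ode} by $1-s$ gives
\[
\big((Z-1)g\big)'=a\Theta(Z)g-(1-\tfrac1n)\,a(Y-1)M-s(Z-1)g .
\]
Integrate over $L_x$. Using \eqref{CS}, \eqref{elow}, \eqref{budget} and $s^2g\le aM$, we get
\begin{equation}\label{Zpt}
|Z(x)-1|\le C\frac a{g(x)}\Big[\Big(\frac\e k\int_{L_x}M\Big)^{1/2}+\frac\e k\Big].
\end{equation}
By Lemma~\ref{tails}, $a/g=ns/(\lambda T)\lesssim\sqrt k/T$ and $\int_{L_x}M\le CT$. Hence
\begin{equation}\label{ZT}
|Z-1|\lesssim\sqrt{\e/T}+\e/T .
\end{equation}

For $x\le x_0$ we may replace $T$ in \eqref{ZT} by $G(x):=\int_{-\infty}^xg$. Indeed, $\int_{L_x}M\le G$ because $M/g$ is increasing. Moreover, integrating $g'=ag-aM$ gives
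\[
aG=g+a\int_{L_x}M\le g\,(1+Cns/\lambda)\lesssim\sqrt k\,g .
\]

Let $A=C^p$ be large, and consider the bounded intervals
\[
I=\{T\ge A\e\},\qquad \tilde I=I\cup\{x\le x_0:G\ge A\e\}.
\]
They contain $I_0$ because $\e$ is small. Put $\eta(x)=\Phi(x)-x$. By \eqref{ZT}, its version with $G$, and Lemma~\ref{tails}(c), we can fix $A$ so that
\begin{equation}\label{good}
|J-1|\le\tfrac1{10}\ \text{ on }\tilde I,\qquad \lambda|\eta|\le\tfrac16\ \text{ on }I .
\end{equation}
Since $g\le M$ on $[x_0,\infty)$, Lemma~\ref{tails}(a),(b) also gives
\begin{equation}\label{outside}
\int_{\R\setminus\tilde I}g\lesssim\e,\qquad \int_{\R\setminus\Phi(I)}M\lesssim\e .
\end{equation}

\begin{lemma}\label{radial}
$H(U,v_1)^2=\int(\sqrt f-\sqrt g)^2\lesssim\e$.
\end{lemma}

\begin{proof}
Let $\tilde\eta$ be the continuous function that equals $\eta$ on $\tilde I$ and is locally constant elsewhere. Let $\tilde f$ be the image of $g$ under $x\mapsto x+\tilde\eta(x)$. Then $\tilde f=f$ on $\Phi(\tilde I)$, so $\int(\sqrt f-\sqrt{\tilde f})^2\lesssim\e$ by \eqref{outside}.

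Next we bound the relative entropy of $\tilde f$ with respect to $g$. We use $(-\log g)''\le ns$, $s(x+t)\le s(x)e^{t_+}$, and $-\int\tilde\eta g'=\int\tilde\eta'g$:
\begin{align*}
\int(\sqrt{\tilde f}-\sqrt g)^2\le\int\tilde f\log\frac{\tilde f}g
&=\int\Big[\log\frac{g(x)}{g(x+\tilde\eta)}-\log(1+\tilde\eta')\Big]g\\
&\le C\int\tilde\eta'^2g+\int ns\,e^{\tilde\eta_+}\tilde\eta^2g .
\end{align*}
By \eqref{good}, $e^{\tilde\eta_+}\le Cw$, where $w(x)=e^{(x_0-x)_+/2}$. Since $\tilde\eta(x_0)=0$, Fubini's theorem and Lemma~\ref{tails}(b) give $\int\tilde\eta^2wM\le C\int|\tilde\eta\tilde\eta'|\,wM/\lambda$. By the Cauchy--Schwarz inequality,
\[
\int ns\,w\,\tilde\eta^2g=a\int\tilde\eta^2wM\le Ca\int\tilde\eta'^2\frac{wM}{\lambda^2}=C\int\tilde\eta'^2\,\frac{nsw}{\lambda^2}\,g .
\]
We have $nsw\lesssim\lambda^2$. This follows from Lemma~\ref{tails}(a) for $x\ge x_0$, and from $s\le2p\,s_0e^{x-x_0}$ for $x\le x_0$. Finally, $\int\tilde\eta'^2g\le C\int\Psi(Z)g\le C\e$.
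\end{proof}

\subsection{The level sets}
We apply the notation of Section~\ref{sets} to $E_\rho/\rho$, so now $h=n\log(|z|/\rho)$. Let $\tau=n\log\rho$.

\begin{lemma}\label{evol}
Let $0<\g\le1/100$, $N=N_\g(E_\rho/\rho)$, and $\chi=\min\{|h|,\g\}$. Then $N$ is Lipschitz in $\tau$ with $|\partial_\tau N|\le8\g$, and at a.e.\ level
\begin{align*}
\partial_\tau N&\le\av{|1-X|\chi}+\g D+\frac{2\g}nN,\\
-\partial_\tau N&\le\av{|1-X|\chi}+\g D+\frac{2.6}nN,\\
\av{X\chi^2}&\le2\g^2D+5N .
\end{align*}
\end{lemma}

\begin{proof}
Let $1_h$ be the indicator of the region beyond $h$. By the coarea formula,
\[
\partial_\tau m(h)=\sgn(h)\big(\av{1_h}-\alpha e^h\big)-m .
\]
This is at most $4$ in absolute value for $|h|\le\g$, which gives the Lipschitz bound. Since $\av{X1_h}=P_h$, we can rewrite the identity as
\[
\partial_\tau m(h)=\sgn(h)\av{(1-X)1_h}+R-\alpha\,|e^h-e^{\ka h}|,\qquad R:=\sgn(h)\Gamma-m .
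\]
We have $t^\ka\ge t$ on $[0,1]$, and
\[
(e^h+m)^\ka-e^{\ka h}\ge m-\frac{(1+h+m/2)\,m}n\qquad\text{for }h,m\ge0 .
\]
Hence \eqref{trunc} gives
\[
-\Big(\frac32+h\Big)\frac mn\le R\le D\quad(h>0),\qquad -D-\frac{3m}{2n}\le R\le\frac{2|h|m}n\quad(h<0).
\]
Integrate over $|h|<\g$, using $\int_{-\g}^\g1_h\,dh=\chi$ and $\int_{-\g}^\g\alpha|e^h-e^{\ka h}|\,dh\le e^\g N/n$. This proves the first two inequalities. For the third, write $\av{X\chi^2}=\int_{-\g}^\g2|h|P_h\,dh$ and note that $P_h\le D+m+2\alpha e^h$ by \eqref{trunc}.
\end{proof}

We let the width $\g$ depend on the level:
\[
\g(x)=\frac a{100\,kW(x)},\qquad N(x)=N_{\g(x)}(E_\rho/\rho).
\]
The function $\g$ is nonincreasing, and it is constant for $x\le x_0$.

By \eqref{budget} there is a regular level $x_1\in I_0$ with $\mathsf e(x_1)\le C\e/k$. Since $\e$ is small, \eqref{elow} gives $Y\ge1/2$ and $nD\le Ca\e/k$ at this level. By Theorem~\ref{iso}, we may translate $u$ so that
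\begin{equation}\label{start}
N(x_1)\le Ca\e/k,\qquad\text{that is,}\qquad N(x_1)/\g(x_1)\le C\e .
\end{equation}

\begin{lemma}\label{prop}
$\displaystyle\int_I\frac N\g\,M\lesssim\e$.
\end{lemma}

\begin{proof}
At a level with $Y\in[1/2,2]$, \eqref{elow} gives $\av{\Psi(X)}+D\le C\mathsf e$. By Lemma~\ref{evol},
\[
\av{\chi^2}\le2\av{X\chi^2}+4\g^2\av{\Psi(X)}\le C(N+\g^2\mathsf e).
\]
Then \eqref{CS} gives $\av{|1-X|\chi}\le C(\sqrt{\mathsf eN}+\g\mathsf e)$. At any other level $\mathsf e\ge c$, and so $|\partial_\tau N|\le C\g\mathsf e$.

On $I$ we have $d\tau/dx=aJ\le1.1\,n/p'$. Moreover $N_\g$ increases with $\g$, and $3/p'\le\min\{3,3k/4\}$. It follows that, a.e.\ on $I$,
\[
\sgn(x-x_1)\,N'\le\vartheta N+Ca\big(\sqrt{\mathsf eN}+\g\mathsf e\big),
\]
where $\vartheta=3/4$ for $x>x_1$ and $\vartheta=\min\{3,3k/4\}$ for $x<x_1$.

Integrate this inequality from $x_1$ by Gronwall's lemma, multiply by $M/\g$, and integrate over $I$. Fubini's theorem and Lemma~\ref{tails}(b) give
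\[
\int_I\frac N\g M\le C\frac{N(x_1)}{\g(x_1)}+Ca\int_I\frac{\mathsf e}\lambda M+C\Big(\int_I\frac N\g M\Big)^{1/2}\Big(\int_I\frac{a^2}{\g\lambda^2}\,\mathsf e\,M\Big)^{1/2}.
\]
Since $a^2/(\g\lambda^2)=100\,akW/\lambda^2\lesssim a\le k$, the claim follows from \eqref{budget} and \eqref{start}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hell}]
Let $u^\sharp=v_1\circ U^{-1}\circ u$, where $v_1$ is viewed as a function of the radius. The pairs $(u,u^\sharp)$ and $(U,v_1)$ are equimeasurable, so $H(u,u^\sharp)^2\lesssim\e$ by Lemma~\ref{radial}.

It remains to bound $H(u^\sharp,v_1)$. Write $F=v_1^{p^*}$. For $t,t'>0$,
\[
(\sqrt t-\sqrt{t'})^2\le C\Big|\int_t^{t'}\min\{1,|\log(y/t)|\}\,dy\Big| .
\]
Apply this with $t=F(|z|)$ and $t'=u^\sharp(z)^{p^*}$. The value $y=F(\rho)$ lies strictly between $t$ and $t'$ only if $z\in E_\rho\Delta B_\rho$. Since $-|B_\rho|\,dF(\rho)=M(\xi)\,d\xi$, we get
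\[
H(u^\sharp,v_1)^2\le C\int_\R\frac{M(\xi)}{|B_\rho|}\int_{E_\rho\Delta B_\rho}\min\Big\{1,\Big|\log\frac{F(|z|)}{F(\rho)}\Big|\Big\}\,dz\,d\xi .
\]
By \eqref{outside}, the levels $\xi\notin\Phi(I)$ contribute $\lesssim\e$.

Now let $\xi=\Phi(x)$ with $x\in I$. By \eqref{good} and Lemma~\ref{tails}(a), $M(\xi)J\le CM(x)$ and $ns(\xi)\le CkW(x)$. For $|h|\le\g(x)$ we have $|h|\le a$, and so
\[
\Big|\log\frac{F(|z|)}{F(\rho)}\Big|\le ns(\xi)\,e^{|h|/a}\,\frac{|h|}a\le C\frac{|h|}{\g(x)} .
\]
These levels therefore contribute at most $C\int_I(N/\g)M$, which is $\lesssim\e$ by Lemma~\ref{prop}.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}\label{secmain}

Write $\E(w)=S^{-p}\|\na w\|_{L^p}^p$ and $q=p/p^*=1-p/n$. Note that $K\ge\max\{n+p',4\}$.

\begin{proposition}\label{grad}
If $u$ is admissible and $K\delta\le3$, there is a bubble $v$ with $\E(u-v)^{\zeta/p}\lesssim K\delta$.
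\end{proposition}

Given a bubble $v$, set $d\nu=v^{p^*}dz$, $\vphi=u/v$, and $\psi=\vphi^{p^*}$. Since $-\Delta_pv=S^pv^{p^*-1}$,
\[
\B(w):=S^{-p}\int\big(|\na w|^p-|\na v|^p-p|\na v|^{p-2}\na v\cdot\na(w-v)\big)=\E(w)-1-p\int\Big(\frac wv-1\Big)d\nu .
\]
By \eqref{vec}, and H\"older's inequality when $p<2$,
\begin{equation}\label{BE}
\E(w-v)^{\zeta/p}\lesssim p'\,\B(w)\qquad\text{whenever }\E(w)\le C .
\end{equation}
Let $Q(t)=(t^{p^*}-1)/p^*-(t-1)\ge0$. Since $\int\psi\,d\nu=1$,
\begin{equation}\label{BQ}
\B(u)=\delta+p\int(1-\vphi)\,d\nu=\delta+p\int Q(\vphi)\,d\nu .
\end{equation}
Unless we say otherwise, $v$ is the bubble of Proposition~\ref{hell} and $H^2=\int(\sqrt\psi-1)^2d\nu$. We prove Proposition~\ref{grad} in three ranges of $p$.

\subsection{The case $p\le3/2$}
Here $p^*\le6$, so $H^2\le C(n+p')\delta$. Let $u_1=\min\{u,2v\}$, $u_2=\max\{u,2v\}$, and
\[
m=\int(u^{p^*}-u_1^{p^*})\le CH^2 .
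\]
The Sobolev inequality gives $\E(u_2)\ge(2^{p^*}+m)^q\ge2^p+qm-Cm/n$. Since $\E(u_1)+\E(u_2)=1+\delta+2^p$, we obtain
\[
\B(u_1)=\E(u_1)-1+qm+p\int Q(u_1/v)\,d\nu\le\delta+\frac{Cm}n+p\int Q(u_1/v)\,d\nu .
\]
On $[0,2]$ we have $Q(t)\le C(p^*-1)(t-1)^2$, and $p^*-1=p^*k/n$. Hence $\B(u_1)\le\delta+CkH^2/n$. By \eqref{BE} and $kp'=n+p'$,
\[
\E(u_1-v)^{2/p}\le CK\delta .
\]

On $\{u>2v\}$ we have $\na(u_1-v)=\na v$. Therefore
\[
\E(u-u_1)\le CS^{-p}\int_{\{u>2v\}}(|\na u|^p+|\na v|^p)\le C\big(\E(u)-\E(u_1)\big)+C\E(u_1-v).
\]
Finally, $\E(u)-\E(u_1)\le1+\delta-(1-m)^q\le\delta+m\le CK\delta$. Since $K\delta\le3$ and $2/p>1$, we conclude that $\E(u-v)^{2/p}\le CK\delta$.

\subsection{The case $3/2<p\le3n/4$}
For $p>3/2$ we have $p'<3$, so by \eqref{BE} it is enough to show $\B(u)\lesssim n\delta$. We have $Q(\vphi)\le(\psi-1-\log\psi)/p^*$ everywhere, and $Q(\vphi)\le1-\vphi$ where $\vphi\le1$. Hence
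\begin{equation}\label{Qb}
Q(\vphi)\le\frac C{p^*}(\sqrt\psi-1)^2+(2^{-1/p^*}-\vphi)_+\le C(\sqrt\psi-1)^2 .
\end{equation}
By \eqref{BQ}, $\B(u)\lesssim\delta+H^2\lesssim np^*\delta$. This suffices, because $p^*\le4p$ in the present range.

\subsection{The case $p>\max\{3/2,\,3n/4\}$}
Now $C^n\lesssim1$ and $H^2\lesssim p^*\delta$, but $p^*$ may be arbitrarily large. We show that $\B(u)\lesssim\delta$ for a suitable bubble.

Computing $\|\na v_1\|_{L^p}$ gives
\begin{equation}\label{Sc}
S\,c_0^{1/n}=p'a^{1/p}(\beta-1)^{1/p'}\lesssim(p^*)^{-1/p'} .
\end{equation}
We also use the Poincar\'e inequality \cite[(7.45)]{GT}. For a ball $B_r$, a subset $A$ of at least half its measure, and $1\le\ell<\infty$, it gives
\begin{equation}\label{GT}
\|w-w_A\|_{L^\ell(B_r)}\le2^{n+1}r\,\|\na w\|_{L^\ell(B_r)},
\end{equation}
where $w_A$ is the mean of $w$ on $A$.

\begin{lemma}\label{lower}
Let $v$ be any bubble, let $0<t\le1$, and put $j=\nu(\vphi<t)$. If $1-j\gtrsim1$, then
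\[
\int(t-\vphi)_+\,d\nu\lesssim j/p^*+(j/p^*)^{1/p'}\B(u)^{1/p}.
\]
\end{lemma}

\begin{proof}
We may assume $v=v_1$. Let $w=(t-\vphi)_+$ and $r=|z|$. The density of $\nu$ equals $c_0\max\{1,r\}^{-np'}$ up to a factor $2^n$, and $np'-n\ge1$. For $r>1$,
\[
|w(r\theta)-w_B|\le\int_{1/2}^r|\na w(\rho\theta)|\,d\rho+2\int_{1/2}^1|w(\rho\theta)-w_B|\,d\rho .
\]
Fubini's theorem and \eqref{GT} with $\ell=1$ give $\int|w-w_B|\,d\nu\lesssim\int(1+r)|\na w|\,d\nu$. Also $(1-j)w_B\le\int|w-w_B|\,d\nu$. Thus
\[
\int w\,d\nu\lesssim\int_{\{\vphi<t\}}(1+r)(|\na u|+|\na v|)\,v^{p^*-1}\,dz .
\]
Since $(1+r)|\na v|/v\le2p'(\beta-1)\lesssim1/p^*$, the region $\{|\na u|\le2|\na v|\}$ contributes $\lesssim j/p^*$.

By \eqref{vec}, the integral of $|\na u|^p$ over the remaining region is $\lesssim S^p\B(u)$. Moreover,
\[
(1+r)v^{p^*-1}=(1+r)v^{p^*/n}v^{p^*/p'}\le2c_0^{1/n}v^{p^*/p'}.
\]
H\"older's inequality and \eqref{Sc} finish the proof.
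\end{proof}

\emph{Small deficit.} Suppose $p^*\delta\le C^{-p}$ with $C$ large. For $t=2^{-1/p^*}$ we have $j\le CH^2\lesssim p^*\delta$, and so $j\le1/2$. By \eqref{BQ}, \eqref{Qb} and Lemma~\ref{lower},
\[
\B(u)\lesssim\delta+\delta^{1/p'}\B(u)^{1/p}.
\]
Since $p'<3$, this gives $\B(u)\lesssim\delta$.

\emph{Large deficit.} Suppose now that $\Lambda:=p^*\delta\gtrsim1$. It is enough to find a bubble $v$ and a number $t\le1$ such that
\begin{equation}\label{goal}
1-t\lesssim\delta,\qquad\nu(\vphi\ge t)\gtrsim1 .
\end{equation}
Indeed, $1/p^*\lesssim\delta$, so \eqref{BQ} and Lemma~\ref{lower} then give $\B(u)\lesssim\delta+\delta^{1/p'}\B(u)^{1/p}$ again.

Let $\varpi(t)=t^{p^*}|\{u>t\}|$. Since $g\ge M/3$, \eqref{budget} provides a point $x\in I_0$ with $\Theta(Z)\lesssim\Lambda$. There $J^{1/n}\lesssim\Lambda$ and $g\ge c$. The value $t_0$ of $U$ at this level satisfies $\varpi(t_0)=g/(aJ)$, and so
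\[
\log(1/\varpi(t_0))\lesssim\Lambda .
\]
Let $t_1=e^{-1/p^*}t_0$ and $w=(u-t_1)_+$. By the Sobolev inequality,
\[
\E(\min\{u,t_1\})\ge\varpi(t_1)^q\ge1-q\log(e/\varpi(t_0)).
\]
Hence $\E(w)\lesssim\delta+q\Lambda\lesssim\delta$.

Suppose that $w$ vanishes on at least half of every ball of radius $r$. Averaging the $p$-th power of \eqref{GT} over all centers gives $\|w\|_{L^p}\lesssim rS\delta^{1/p}$. On $\{u>t_0\}$ we have $w\ge t_0/(2p^*)$. By \eqref{Sc}, it follows that
\[
\varpi(t_0)^{1/p}\lesssim\big(r^nt_1^{p^*}/c_0\big)^{1/n}\Lambda^{1/p}.
\]
This inequality is false if $r$ is defined by $r^nt_1^{p^*}/c_0=e^{-A\Lambda}$ with $A=C^p$ large. For this $r$, therefore, $u>t_1$ on at least half of some ball $B_r(y)$.

Let $v$ be the bubble with center $y$ and scale $r$. Since $v^{p^*}\le c_0r^{-n}$, we have $\vphi\ge t:=e^{-A\delta}$ on that half ball. Its $\nu$-measure is at least $2^{-n-1}c_0|B|\ge2^{-n-1}/p$. This proves \eqref{goal} and completes the proof of Proposition~\ref{grad}.

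\subsection{Conclusion}

\begin{proof}[Proof of \eqref{mainineq}]
Normalize $\|u\|_{L^{p^*}}=1$ and put $\delta=\E(u)-1$. Since $0\in\M$, the left side of \eqref{mainineq} is at most $1$, so we may assume $K\delta\le1$. Changing the sign of $u$ if necessary, we may assume $m:=\int u_-^{p^*}\le1/2$. Write
\[
\delta=\big[\E(u_+)-(1-m)^q\big]+\big[\E(u_-)-m^q\big]+\big[(1-m)^q+m^q-1\big].
\]
All three brackets are nonnegative, and the last is at least $m^q-m\ge m^q/(2n)$. Hence $\E(u_-)\le Cn\delta$, and the normalized positive part $\bar u$ satisfies $\E(\bar u)-1\le2\delta$.

Approximate $\bar u$ in $\dot W^{1,p}$ by admissible functions. Proposition~\ref{grad} gives
\[
\inf_{v\in\M}\E(u_+-v)^{1/p}\le(C^pK\delta)^{1/\zeta}\le C(K\delta)^{1/\zeta}.
\]
Since also $\E(u_-)^{1/p}\le C(K\delta)^{1/\zeta}$, \eqref{mainineq} follows.
\end{proof}

\begin{proof}[Optimality, and proof of Corollary \ref{cor}]
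First let $u=v_1-v_1(\cdot-y)$ with $|y|\to\infty$. Then $\delta(u)/\|\na u\|_{L^p}^p\to1-2^{-p/n}\le p/n$. Every $v\in\M$ has constant sign, so
\[
\|\na(u-v)\|_{L^p}\ge S\min_\pm\|u_\pm\|_{L^{p^*}}\to S .
\]
The relative distance is thus at least $2^{-1/p}$ in the limit. This shows $c_{n,p}\le2^{\zeta/p}p/n$, which proves optimality when $p'\le4n$, since then $K\le25n$.

Now let $p'>4n$, so that $\zeta=2$, $a<1/4$ and $\beta>7/4$. Let $A$ be the diagonal matrix with $\lfloor n/2\rfloor$ entries $1$, equally many entries $-1$, and one entry $0$ if $n$ is odd. Put $u_t(z)=v_1(e^{tA}z)$. Then $\|u_t\|_{L^{p^*}}=1$ and, for small $t$,
\[
\E(u_t)=\int|e^{tA}\theta|^p\,d\sigma\le(\cosh2t)^{p/2}\le1+Ct^2 .
\]
Near $v_1$, the set $\M$ is a finite-dimensional $C^1$ submanifold of $\dot W^{1,p}$. Hence
\[
\operatorname{dist}(u_t,\M)=|t|\operatorname{dist}(w,T_{v_1}\M)+o(t),\qquad w=rv_1'(r)\,\theta\cdot A\theta .
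\]
Let $O$ be a permutation of the coordinates with $O^{T}AO=-A$. The contraction
\[
F\mapsto\tfrac14\big[F(z)+F(-z)-F(Oz)-F(-Oz)\big]
\]
fixes $w$. It annihilates $T_{v_1}\M$, which is spanned by radial functions and odd functions. Since $(rv_1')'=p'(1-\beta s)v_1'$, we get
\[
\operatorname{dist}(w,T_{v_1}\M)\ge\|\partial_rw\|_{L^p}\ge Sp'\int|1-\beta s|\,\mu\,dx\int|\theta\cdot A\theta|\,d\sigma .
\]
The last integral is at least $c/\sqrt n$, as one sees by writing it as a Gaussian expectation.

For the first integral, Lemma~\ref{tails}(b) gives $M\le C$, because $\omega\le k\le5/4$. So $\mu\le C$ on $\{s\le2/3\}$. For small $c'$, the set $\{|1-\beta s|\le c'\}$ lies in $\{s\le2/3\}$ and has length at most $Cc'$. Hence $\int|1-\beta s|\mu\ge c$.

Letting $t\to0$ gives $c_{n,p}\le Cn/p'^2\le C/K$. This proves optimality in the remaining range. The corollary follows, since $K$ is comparable to $\max\{n,p'^2/n\}$.
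\end{proof}

\section{The isoperimetric inequality: proof of Theorem \ref{iso}}\label{seciso}

We use the normalizations of Section~\ref{sets}. In them, the divergence theorem reads $\int_{\partial F}\mathbf V\cdot\nn=\frac1n\int_F\operatorname{div}\mathbf V$, where $\nn$ is the outer normal. The \emph{excess} of a set $F$ in a region is the integral of $1-\nn\cdot\theta$ over the part of $\partial F$ in that region.

We will fix a small absolute constant $\g$, and then a much smaller one $\eta_0$. Constants $C_\g$ depend only on $\g$.

\subsection{A stretching lemma}
Cutting off the outer part of a set along a sphere costs too much perimeter for our purposes. We close it up with a cusp instead.

\begin{lemma}\label{stretch}
Let $0<h_1<h_2\le\g$ with $h_2-h_1\ge\g/4$. Let $F$ be bounded, with piecewise smooth boundary meeting $\partial B^{h_2}$ in a set of zero area. Let $m_1$ and $\X_F$ be the volume and the excess of $F$ in $\{h_1<h<h_2\}$. Let $m_2$ be its volume in $\{h>h_2\}$, and put
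\[
\Gamma_F=P(F;\{h>h_2\})-\operatorname{area}(F\cap\partial B^{h_2}).
\]
If $m_1+m_2\le t_*$ and $C_\g t_*<1$, then
\[
m_2\log\frac1{C_\g t_*}\le n(\Gamma_F-m_2)+C_\g(n\X_F+m_1).
\]
\end{lemma}

\begin{proof}
Put $t=(h-h_1)/(h_2-h_1)$. Send the radius $r=e^{h/n}$ to $\phi=e^{h_2/n}t^{2/(n-1)}$ for $h_1<h<h_2$, and keep it fixed for $h\ge h_2$. Let $F'$ be the image of $F\cap\{h>h_1\}$.

The radial and tangential parts $\nn_r,\nn_\theta$ of the area-weighted normal are multiplied by
\[
A_1=(\phi/r)^{n-1},\qquad A_2=(\phi/r)^{n-2}\,d\phi/dr,
\]
respectively. The choice of $\phi$ gives $A_1+A_2^2/A_1\le C\g^{-2}$. Distinguishing the cases $\nn_r\ge1/2$ and $\nn_r<1/2$, we find
\[
\big(A_1^2\nn_r^2+A_2^2|\nn_\theta|^2\big)^{1/2}-A_1\nn_r\le C(A_1+A_2^2/A_1)(1-\nn_r).
\]
So the excess of $F'$ in $B^{h_2}$ is at most $C_\g\X_F$.

Let $\alpha_F(h)$ be the fraction of $\partial B^h$ that lies in $F$. The divergence theorem for the field $\theta$ on $F'\cap B^{h_2}$ gives
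\[
P(F')\le\Gamma_F+C_\g\X_F+\int\alpha_F\,d(\phi^{n-1}).
\]
Moreover, $m':=|F'\cap B^{h_2}|=\int\alpha_F\,d(\phi^n)\le C_\g m_1$, and
\[
d(\phi^{n-1})-d(\phi^n)\le(1-\phi)\,d(\phi^{n-1})\le\frac Cn\,t\log\frac1t\,dt\le\frac Cn\,dt .
\]
Hence
\[
(m_2+m')^\ka\le P(F')\le\Gamma_F+m'+C_\g(\X_F+m_1/n).
\]
The lemma follows from $y^\ka\ge y+\frac yn\log\frac1y$.
\end{proof}

\subsection{The local estimate}
Call a set \emph{polyhedral} if it is a finite union of convex polytopes. Its boundary meets every sphere in a set of zero area. Let $N^*(E)=\inf_yN_\g(E-y)$.

\begin{proposition}\label{local}
If $E$ is polyhedral, $|E|=1$, and $N^*(E)\le\eta_0$, then $N^*(E)\le CnD(E)$.
\end{proposition}

\begin{proof}
The infimum is attained, because $N_\g(E-y)\ge\g$ for large $|y|$. So we may assume $N:=N_\g(E)=N^*(E)$. Let $\W=\{|h|<\g\}$, and let $\X$ be the excess of $E$ in $\W$. Put
\[
m_\pm=m(\pm\g)\le N/\g,\qquad N_0=\int_{-\g}^\g|h|\alpha e^h\,dh,\qquad L=nD+N .
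\]
Then $N=N_0+\g(m_++m_-)$.

\smallskip
\noindent\emph{Step 1: the excess.} Apply the divergence theorem to the field $\theta$ on $E\cap\W$ and on $B\cap\W$, and subtract. This gives
\[
D=\X+\Gamma(\g)+\Gamma(-\g)+\ka\int_{-\g}^\g\sgn(h)\,\alpha e^{\ka h}\,dh .
\]
Let $G_\pm=\Gamma(\pm\g)\mp\ka e^{\mp\g/n}m_\pm$, and let $\bar h=\max\{-\g,\min\{h,\g\}\}$. Since $\int_\R\sgn(h)\alpha e^h\,dh=0$,
\[
D-\X-G_+-G_-=\ka\int_\R\sgn(h)(e^{-\bar h/n}-1)\,\alpha e^h\,dh\ge-e^\g N/n .
\]
By \eqref{trunc}, $nG_\pm\ge-Cm_\pm^2\ge-\g N$ if $\eta_0$ is small. Therefore
\begin{equation}\label{exc}
n\X\le(1+C\g)L,\qquad nG_\pm\le2L .
\end{equation}

Let $\Sigma$ be the set of directions $\theta$ whose outward ray enters $E$ at some point of $\W$. At such a point $\nn\cdot\theta\le0$, so the area formula gives $\sigma(\Sigma)\le e^\g\X$.

\smallskip
\noindent\emph{Step 2: the part near the sphere.} Define
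\[
w(\theta)=\int_{-\g}^\g(1_E-1_B)(e^{h/n}\theta)\,e^{\ka h}\,dh,\qquad |w|\le2\g .
\]
We have $N_\g(E-y)=\int_{E-y}\bar h-\int_B\bar h$. Minimality at $y=0$ therefore gives $\int w\,\theta\,d\sigma=0$. The mean $\bar w$ of $w$ satisfies $|\bar w|\le m_++m_-+2N$, so $\bar w^2\le\g N$ if $\eta_0$ is small.

On the sphere, let $\psi=(n-\Delta)^{-1}w$ and $\mathbf V=3\na\psi$. Extend $\mathbf V$ to $\W$ as a $0$-homogeneous field; it is continuous and of class $W^{1,2}$. The sphere has nonnegative Ricci curvature, so $\|\na e^{t\Delta}w\|_\infty\le\|w\|_\infty/\sqrt{2t}$ by \cite[Theorem 4.7.2]{BGL}. Integrating against $e^{-nt}dt$ gives $|\mathbf V|\le6\g$.

Since $\mathbf V\perp\theta$, we have $1-\nn\cdot\theta\ge-\mathbf V\cdot\nn-|\mathbf V|^2/2$. The divergence theorem for $\mathbf V$, and for the divergence-free field $|\mathbf V|^2e^{-\ka h}\theta$, gives
\[
-\int_{\partial E\cap\W}\mathbf V\cdot\nn=-\frac3n\int w\,\Delta\psi\,d\sigma,\qquad
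\int_{\partial E\cap\W}|\mathbf V|^2\le e^\g\int|\mathbf V|^2d\sigma+C\g^2\X .
\]
Expand $w=\sum w_\ell$ in eigenfunctions of $-\Delta$, where $\ell$ denotes the eigenvalue. The component with $\ell=n-1$ vanishes, and all other nonzero eigenvalues are at least $2n$. Hence
\[
(1+C\g^2)\,n\X\ge\sum_\ell\frac{3\ell}{\ell+n}\Big(1-\frac{3e^\g n}{2(\ell+n)}\Big)\|w_\ell\|_2^2\ge(2-e^\g)\big(\|w\|_2^2-\bar w^2\big).
\]

For a.e.\ $\theta\notin\Sigma$, the slice of $E$ in $\W$ is $\{h<h_\theta\}$ for some $h_\theta\in[-\g,\g]$. Such a ray contributes at most $e^\g h_\theta^2/2\le e^{3\g}w(\theta)^2/2$ to $N_0$. The rays in $\Sigma$ contribute at most $C\g^2\X$ in total. With \eqref{exc}, we obtain
\begin{equation}\label{N0}
2N_0\le(1+C\g)\,n\X+C\g N\le(1+C\g)L .
\end{equation}

\smallskip
\noindent\emph{Step 3: the far parts.} Apply Lemma~\ref{stretch} to $F=E$ with $(h_1,h_2)=(\g/2,\g)$. Here $m_1+m_2\le2N/\g$ and $\Gamma_F-m_2\le G_+$. By \eqref{exc},
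\[
m_+\log\frac1{C_\g\eta_0}\le C_\g L .
\]
So $m_+\le L$ if $\eta_0$ is small.

Next let $F$ be the image of $(B\setminus E)\cap\W$ under the inversion $h\mapsto-h$, and take $(h_1,h_2)=(\g/4,\g/2)$. Taking the complement and inverting each reverse the radial part of the normal. On the cap $\partial F\cap\partial B^\g$ the normal is $\theta$. So the excess of $F$ in $\{h>0\}$ is at most $C\X$. The divergence theorem for $\theta$ on $F\cap\{h>h_2\}$ then gives $\Gamma_F\le C\X+m_2$. Also $m_1+m_2\le CN/\g$. For $\eta_0$ small, Lemma~\ref{stretch} yields
\[
\int_{\g/2}^\g\alpha(-h)\,dh\le m_2\le\g L .
\]
Since $\alpha(-\g)\le\alpha(-h)+\sigma(\Sigma)$ for $0<h<\g$, we get $\alpha(-\g)\le CL$. Now $\Gamma(-\g)\ge-\alpha(-\g)$, and so
\[
\tfrac12m_-\le G_--\Gamma(-\g)\le CL ,
\]
with $C$ independent of $\g$.

Combining these bounds with \eqref{N0} gives $N\le(\frac12+C\g)(nD+N)$. We now fix $\g$ so that $C\g\le1/4$, and obtain $N\le3nD$.
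\end{proof}

\subsection{From local to global}

\begin{proof}[Proof of Theorem \ref{iso}]
The functional $N^*$ is continuous in $L^1$, so by approximation we may assume that $E$ is polyhedral.

The polarization of $E$ with respect to a half-space $\Pi$ is
\[
E^\Pi=\big((E\cup E')\cap\Pi\big)\cup\big((E\cap E')\setminus\Pi\big),
\]
where $E'$ is the reflection of $E$ in $\partial\Pi$. Polarization preserves volume and does not increase perimeter. Moreover, $B$ is an $L^1$ limit of sets obtained from $E$ by finitely many polarizations \cite{BS,VS}. Polyhedral sets remain polyhedral, up to null sets.

Translate $\Pi$ from a position where it contains $E$ to its final position. This joins $E$ to $E^\Pi$ by a path of polarizations of $E$ that is continuous in $L^1$. Hence, if $N^*(E)>\eta_0$, there is a polyhedral set $\tilde E$ with $|\tilde E|=1$, $N^*(\tilde E)=\eta_0$, and $D(\tilde E)\le D(E)$. Proposition~\ref{local} gives $\eta_0\le CnD(E)$, while $N^*(E)\le2\g$.

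So $N^*(E)\le CnD(E)$ in all cases. Since $N_1\le N_\g/\g$, this proves \eqref{isoineq}. The last statement of the theorem follows from $|E\Delta B|\le3t+N_1(E)/t$, which holds for $0<t\le1$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{tails}]
We have
\[
|\lambda'|\le V''=(n+1)s(1-s)\le\omega+|V'|\le3\sqrt\omega\,\lambda\le3\lambda^2 .
\]
So $1/\lambda$ is $3$-Lipschitz. Since $|(\log M)'|\le\lambda$ and $0\le(\log s)'\le1$, this gives the first claim in (a). The other claims in (a) follow from $kW\le k+|V'|$ and $k\le2p\omega$.

Let $x'\in L_x$ and $\varrho=|\int_x^{x'}\lambda|$. The bound on $V''$ and the identity $W=1+(V')_+/k$ give
\begin{equation}\label{poly}
\lambda(x)\le\lambda(x')\le(1+3\varrho)\lambda(x),\qquad W(x')\le(1+3\varrho)W(x).
\end{equation}
We claim that
\begin{equation}\label{decay}
M(x')\le CM(x)\exp\big(-\vartheta|x'-x|-\varrho/20\big).
\end{equation}
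It suffices to show that $\int(\vartheta+\lambda/20-|V'|)_+\le C$ on each side of $x_0$.

Put $y=|x-x_0|$, and let $\ell=\beta$ on the right and $\ell=k$ on the left. A direct computation gives
\[
\frac1{|V'|}=\frac1\ell+\frac1{\omega(e^y-1)} .
\]
The integrand equals $\frac{19}{20}(t-|V'|)_+$, where $t=(20\vartheta+\sqrt\omega)/19$. Since $\vartheta\le3\ell/4$ and $\sqrt\omega\le\ell$, we have $t\le0.85\,\ell$. So $|V'|<t$ forces $y\le7t/\omega$. The integral is therefore at most $7t^2/\omega\le C$, which proves \eqref{decay}.

To prove the tail bound in (b), use \eqref{poly}, \eqref{decay} and $|dx'|\le d\varrho/\lambda(x)$. Its extension to $x\in I_0$ follows from (a). Since $\int M=1$, the tail bound at $x_0$ gives $T(x_0)\ge c$, and (a) gives $T(x_0)\le C$.

For (c), let $x''$ lie between $x_0$ and $x$, and let $\varrho=|\int_{x''}^x\lambda|$. By \eqref{poly} and \eqref{decay},
\[
T(x'')^{-1/2}\le CT(x)^{-1/2}e^{-\varrho/40},\qquad \frac1{\lambda(x'')}\le\frac{1+3\varrho}{\lambda(x)} .
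\]
Integrating in $\varrho$ gives (c).
\end{proof}

\end{document}
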